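\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\sc Proof}:}{\hfill$\Box$\medskip}

\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\dl}{{\rm dl}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\begin{center}{\bf Character heights and the derived length of defect groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a defect group of a $p$-block of a finite group has derived length at most $C\log_2(h+2)$, where $h$ is the largest height of an irreducible character in the block and $C$ is an absolute constant. This is a quantitative form of one implication of Brauer's height zero conjecture, and it is best possible apart from the value of $C$.
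\end{abstract}

\section{Introduction and main results}

Let $B$ be a $p$-block of a finite group $G$, with defect group $D$. The height $\hgt(\chi)$ of $\chi\in\Irr(B)$ is defined by $\chi(1)_p=p^{\hgt(\chi)}|G:D|_p$, and we write $h(B)$ for the largest height occurring in $B$. Brauer's height zero conjecture, now a theorem \cite{KM,MNST,Ru}, says that $h(B)=0$ if and only if $D$ is abelian. It leaves open whether a block with only small heights must have a defect group of small derived length $\dl(D)$. For $p$-solvable groups this has been known since 1984, when Gluck and Wolf \cite{GW1,GW2} obtained $\dl(D)\le 2h(B)+1$. For arbitrary finite groups no bound was known, as far as we are aware, even when $h(B)=1$. Using the classification of finite simple groups, we answer the question for all blocks and all primes.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $p$ is a prime and $B$ is a $p$-block of a finite group with defect group $D$, then
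\[
\dl(D)\le C\log_2(h(B)+2).
\]
\end{theorem}

The logarithm cannot be replaced by a function of slower growth. Indeed the group of upper unitriangular $n\times n$ matrices over $\bF_p$ has derived length $\lceil\log_2n\rceil$, and its unique block has $h(B)\le n^2/4$.

\begin{corollary}\label{sylow}
Let $P$ be a Sylow $p$-subgroup of $G$, let $Z$ be a central $p'$-subgroup and let $\lambda\in\Irr(Z)$. Suppose either that $p^{h+1}$ divides the degree of no irreducible character in the principal block, or that it divides the degree of no irreducible character lying over $\lambda$. Then $\dl(P)\le C\log_2(h+2)$.
\end{corollary}

The comparison of heights with the structure of a nonabelian defect group is the subject of questions and conjectures in \cite{Mo04,MN}. For results on particular families of groups see \cite{FLZ,GMS}, and for a recent discussion see \cite[Section 4.2]{Mo26}. When the hypothesis is imposed on all irreducible characters of $G$, the structure of $P$ is controlled by results of Moret\'o and Wolf \cite{MW} for solvable groups and of Yang and Qian \cite{YQ} in general. Corollary \ref{sylow} shows that, for the derived length, the principal block suffices.

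Our strategy is taken from An and Eaton's classification of blocks with extraspecial defect groups \cite{AE}. They use Fong--Reynolds and K\"ulshammer--Puig reductions to reach a \emph{reduced} block, and then study $O_p(G)$ and the components of $G$ separately. In their work the defect group is given, and it restricts the generalised Fitting subgroup. Here only the heights are given. The reduction is useful because, for a reduced block, heights control both the orbits of $G$ on characters of the generalised Fitting subgroup and certain relative character degrees.

Orbit lengths alone do not suffice. For example, every orbit of $A_n$ on subsets has odd length when $n+1$ is a power of $2$. This obstacle is removed by the following result.

\begin{theorem}\label{alt}
Let $N\lhd G$ and $\theta\in\Irr(N)$. Suppose that $p^{h+1}\nmid\chi(1)/\theta(1)$ for all $\chi\in\Irr(G)$ lying over $\theta$. If $A_n$ is a composition factor of $G/N$, then $n<p^{32}(h+2)$.
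\end{theorem}

We make no attempt to optimise the constants. Nor do we treat the stronger problems of bounding $\dl(D)$ by the number of distinct heights, or of bounding the character degrees of $D$ in terms of $p^{h(B)}$.

Section \ref{background} fixes notation and collects general facts. Alternating groups, and Theorem \ref{alt}, are dealt with in Section \ref{altsec}. In Section \ref{classical} we treat the classical groups and deduce Theorem \ref{main} for quasisimple groups. Section \ref{orbits} concerns orbits of permutation groups and linear groups. The reduction, and the proofs of Theorem \ref{main} and Corollary \ref{sylow}, are in Section \ref{reductions}.

\section{Notation and background results}\label{background}

General references for characters and blocks are \cite{Is} and \cite{Na}. Write $\nu(m)$ for the exponent of $p$ in a nonzero integer $m$, and put $\ell(h)=\log_2(h+2)$. All constants implied by $O(\cdot)$ are absolute; in particular they do not depend on $p$.

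For a finite group $X$ let $\delta(X)$ be the derived length of a Sylow $p$-subgroup. Put $\delta^*(X)=\delta(X/F^*(X))$, where $F^*(X)=E(X)F(X)$ is the generalised Fitting subgroup. For $N\lhd X$ and $\theta\in\Irr(N)$ put
\[
e(X|\theta)=\max\{\nu(\chi(1)/\theta(1)):\chi\in\Irr(X|\theta)\}.
\]
If $X_\theta$ is the stabiliser of $\theta$, then the Clifford correspondence gives
\begin{equation}\label{cliff}
e(X|\theta)=\nu|X:X_\theta|+e(X_\theta|\theta).
\end{equation}

We use without comment that $\delta$ does not increase on passing to subgroups or quotients, that $\delta(X)\le\delta(N)+\delta(X/N)$, and that $\delta(X_1\times X_2)=\max\{\delta(X_1),\delta(X_2)\}$.

\begin{lemma}\label{delta}
\begin{enumerate}[(a)]
\item $\delta(X)\le1+\log_2(1+\nu|X|)$.
\item $\delta(S_n)=\lfloor\log_pn\rfloor$. If $X$ has a faithful representation of degree $n$ in characteristic $r$, then $\delta(X)\le1+\log_pn$ if $r\ne p$, and $\delta(X)\le1+\log_2n$ if $r=p$.
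\item A $p$-group whose irreducible characters have degree at most $p^h$ has derived length $O(\ell(h))$.
\item If $N\lhd X$, then $\delta^*(N)\le\delta^*(X)\le\delta^*(N)+\delta(X/N)$. If the normal subgroups $N_i$ of $X$ have trivial intersection, then $\delta^*(X)\le\max_i\delta^*(X/N_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A $p$-group of derived length $d\ge1$ has class at least $2^{d-1}$.

(b) The first statement follows from the description of the Sylow subgroups by wreath products. Over an algebraically closed field a linear $p$-group is monomial if $r\ne p$, and unitriangular if $r=p$.

(c) There is an abelian subgroup of index at most $p^{4h}$ by \cite[Theorem 12.26]{Is}, and so a normal abelian subgroup of index at most $p^{8h}$ by the Chermak--Delgado theorem \cite[Theorem 1.41]{Is2}. Now apply (a).

(d) The first statement holds since $F^*(N)=N\cap F^*(X)$. For the second, recall from \cite[Chapter X, \S13]{HB} that $F^*(X)$ is the largest normal quasinilpotent subgroup, and that quasinilpotence passes to normal subgroups and subdirect products. So the intersection of the preimages of the groups $F^*(X/N_i)$ lies in $F^*(X)$.
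\end{proof}

\begin{lemma}\label{normal}
Let $N\lhd G$, and let $B$ be a block of $G$ with defect group $D$ covering the block $b$ of $N$.
\begin{enumerate}[(a)]
\item Each $\theta\in\Irr(b)$ lies under some $\chi\in\Irr(B)$, and $\hgt(\theta)\le\hgt(\chi)$ for any such $\chi$. In particular $h(b)\le h(B)$.
\item If $b$ is $G$-stable and $C_G(D)\le N$, then $e(G|\theta)\le h(B)$ for all $\theta\in\Irr(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \cite[Theorem 9.4]{Na} together with Murai's inequality \cite[Lemma 2.2]{Mu}. In (b), by \cite[Theorem 15.1]{Al}, $B$ is the only block covering $b$, the group $D\cap N$ is a defect group of $b$, and $p\nmid|G:DN|$. Hence every $\chi\in\Irr(G|\theta)$ lies in $B$ and has height $\hgt(\theta)+\nu(\chi(1)/\theta(1))$.
\end{proof}

If $Z$ is a central $p$-subgroup of $G$, then inflation gives a bijection between the blocks of $G/Z$ and those of $G$. The defect groups correspond under the quotient map, so inflation preserves heights \cite[Theorem 9.10]{Na}. For central $p'$-subgroups we need the following.

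\begin{lemma}\label{maxdef}
Let $Z$ be a central $p'$-subgroup of $G$ and $\lambda\in\Irr(Z)$. Then $G$ has a block of maximal defect all of whose characters lie over $\lambda$.
\end{lemma}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup. The character induced from $1_P\times\lambda$ has $p'$-degree, so it has an irreducible constituent of $p'$-degree. Take the block of this constituent.
\end{proof}

\begin{lemma}\label{two}
A group of automorphisms of $G$ stabilising a block $b$ of positive defect has at least two orbits on $\Irr(b)$.
\end{lemma}

\begin{proof}
The group permutes two bases of the span of $\Irr(b)$, and so has the same number of orbits on each. One is $\Irr(b)$. The other is given by the columns of the generalised decomposition matrix of $b$. Some of these columns belong to the identity, and some to nontrivial $p$-elements.
\end{proof}

\begin{theorem}[Navarro--Tiep {\cite[Theorem A]{NT}}]\label{NT}
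If $N\lhd X$, $\theta\in\Irr(N)$ and $e(X|\theta)=0$, then $X/N$ has abelian Sylow $p$-subgroups.
\end{theorem}

Write $\GL_n^\eta(q)$ for the general linear group if $\eta=1$ and the general unitary group if $\eta=-1$, and similarly $\SL_n^\eta(q)$. A partition $\beta$ of $w$ labels a character $\chi^\beta$ of $S_w$ and a unipotent character $\psi_\beta$ of $\GL_w^\eta(q)$.

\begin{lemma}\label{partition}
For each $w$ there is a partition $\beta$ of $w$ such that $\nu(\chi^\beta(1))\ge\lfloor w/p^2\rfloor$, and such that $\nu(\psi_\beta(1))\ge\lfloor w/p^2\rfloor$ whenever $p\mid q-\eta$.
\end{lemma}

\begin{proof}
Granville and Ono \cite{GO} show that for $t\ge4$ there is a $t$-core of every size. Let $\beta$ be a $p^2$-core of size $w$, so that none of its hook lengths $k_1,\dots,k_w$ is divisible by $p^2$. The integral polynomial $f(x)=\prod_{i=1}^w(x^i-1)/(x^{k_i}-1)$ is then divisible by $\Phi_{p^2}(x)^{\lfloor w/p^2\rfloor}$. By the hook formulae $\chi^\beta(1)=f(1)$, and $\psi_\beta(1)$ is a multiple of $f(\eta q)$. Finally $p\mid\Phi_{p^2}(x)$ when $x\equiv1\pmod p$.
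\end{proof}

\section{Alternating groups}\label{altsec}

We begin with the alternating groups themselves, and then consider them as composition factors.

\begin{lemma}\label{altblocks}
Let $L$ be $A_n$ or $2.A_n$, where $n\ge8$.
\begin{enumerate}[(a)]
\item If $b$ is a block of $L$ with defect group $P$, then $\dl(P)=O(\ell(h(b)))$.
\item If $\lambda\in\Irr(Z(L))$, then $e(L|\lambda)\ge\lfloor n/p^3\rfloor-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $p\nmid|Z(L)|$. Let $\tilde b$ be a block covering $b$ of $S_n$, or of a double cover, and let $w$ be its weight. Its defect groups are isomorphic to Sylow $p$-subgroups of $S_{pw}$. Its characters are labelled by the partitions with a given core or, for spin blocks, the bar partitions with a given bar core. The hook or bar lengths divisible by $p$ are $p$ times those of the quotient. For these facts see \cite{Ca,Ol}.

In either case the quotient has a component which may be any partition. Take this component to be the partition $\beta$ of Lemma \ref{partition}, and the others to be empty. The degree formulae give a character $\chi\in\Irr(\tilde b)$ with
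\[
\nu(\chi(1))=\nu(n!)-\nu((pw)!)+\nu(\chi^\beta(1)).
\]
Thus $\hgt(\chi)\ge\lfloor w/p^2\rfloor$, and restriction gives $h(b)\ge\lfloor w/p^2\rfloor-1$. Since $\dl(P)\le\delta(S_{pw})$, part (a) follows. For (b) use the block containing the ordinary or spin character labelled $(n)$, which has weight $\lfloor n/p\rfloor$.

Now let $p=2$ and $L=2.A_n$. Part (a) follows by inflation from $A_n$, as does (b) for trivial $\lambda$. The preimage in $L$ of a product of $\lfloor n/4\rfloor$ four-groups on disjoint sets of size four is a central product of quaternion groups. So faithful irreducible characters of $L$ have degree divisible by $2^{\lfloor n/4\rfloor}$.
\end{proof}

A composition factor need not fix a character of the subgroup below it, so we have to allow for all possible stabilisers. For a finite group $X$, let $\alpha(X)$ be the least value of $e(Y|\theta)$ over all $N\lhd Y$ with $Y/N\cong X$ and all $Y$-invariant $\theta\in\Irr(N)$. Put
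\[
\mu(X)=\min_{H\le X}\bigl(\nu|X:H|+\alpha(H)\bigr).
\]

\begin{lemma}\label{mu}
\begin{enumerate}[(a)]
\item If $N\lhd Y$ and $\theta\in\Irr(N)$, then $e(Y|\theta)\ge\mu(Y/N)$.
\item If $H\le X$, then $\mu(X)\le\nu|X:H|+\mu(H)$.
\item If $X_0\lhd X$, then $\alpha(X)\ge\alpha(X_0)+\mu(X/X_0)$ and $\mu(X)\ge\mu(X_0)+\mu(X/X_0)$.
\item $\mu(S_n)\ge1$ for $n\ge p^2$, and $\alpha(A_n)\ge\lfloor n/p^3\rfloor-1$ for $n\ge8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (\ref{cliff}), and (b) from the definition.

For (c), let $Y/N=X$ and $Y_0/N=X_0$, and let $\theta$ be $Y$-invariant. Choose $\varphi\in\Irr(Y_0|\theta)$ with $\nu(\varphi(1)/\theta(1))\ge\alpha(X_0)$ and apply (a) to $\varphi$. This gives the first inequality. Applying it to a subgroup $H$ of $X$, we see that $\nu|X:H|+\alpha(H)$ is at least
\[
\nu|X_0:H\cap X_0|+\alpha(H\cap X_0)+\nu|X:HX_0|+\mu(HX_0/X_0).
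\]
By (b) this is at least $\mu(X_0)+\mu(X/X_0)$.

For (d), a subgroup of $p'$-index in $S_n$ has nonabelian Sylow $p$-subgroups when $n\ge p^2$, so Theorem \ref{NT} applies. The second statement is Lemma \ref{altblocks}(b), as $2.A_n$ is the Schur cover of $A_n$.
\end{proof}

We need two facts about permutation groups. The first is an application of Bochert's classical argument.

\begin{lemma}\label{bochert}
Let $m\ge p^{30}$, and let $T\le S_m$ have index at most $2p^{7m}$. Then $T$ has a subnormal subgroup $A_k$ with $k\ge m/p^{11}$.
\end{lemma}

\begin{proof}
A group of degree $u$ containing no $3$-cycle has a base of size at most $u/2$. For suppose that a smallest base $\Gamma$ is larger. Its complement is not a base, so some $g\ne1$ is supported in $\Gamma$. Choose a point $x$ moved by $g$, and $g'\ne1$ fixing $\Gamma\setminus\{x\}$ pointwise. The supports of $g$ and $g'$ meet exactly in $x$, so $[g,g']$ is a $3$-cycle.

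The $3$-cycles in $T$ generate a normal subgroup $A_{k_1}\times\dots\times A_{k_t}$, where the factors act naturally on disjoint sets and $k_i\ge3$. Let $k$ be the largest $k_i$ (zero if $t=0$), and put $u=m-\sum k_i$. The pointwise stabiliser of the union of these sets contains no $3$-cycle. Hence
\[
|T|\le m^{u/2}\,t!\prod_ik_i!\le m^{u/2}\prod_i\bigl(m^{1/k_i}k_i\bigr)^{k_i}.
\]
If $k_i\ge\log_2m$, then $m^{1/k_i}k_i\le2k$. Otherwise $m^{1/k_i}k_i\le m^{1/3}\log_2m\le\sqrt m$, since $m\ge2^{30}$. So $|T|^{1/m}\le\max\{2k,\sqrt m\}$. On the other hand $m!\ge(m/3)^m$ gives $|T|^{1/m}\ge m/p^{10}>\sqrt m$. Thus $2k\ge m/p^{10}$.
\end{proof}

\begin{lemma}\label{pcycle}
Let $X\le S_a$ be primitive and contain a $p$-cycle. Then either $|X|\le p^7$, or $X$ has a perfect characteristic subgroup $K\le O^{p'}(X)$ of index at most $2p$.
\end{lemma}

\begin{proof}
If $a\ge p+3$, then $X\ge A_a$ by Jordan's theorem \cite[Theorem 3.3E]{DM}, and we take $K=A_a$. So let $a\le p+2$. If $p\le3$, then $|X|\le120<p^7$.

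Let $p\ge5$, so that a $p$-cycle $c$ generates a Sylow $p$-subgroup. Put $K=O^{p'}(X)$. By the Frattini argument $|X:K|\le|N_{S_a}(\langle c\rangle):\langle c\rangle|\le2p$. If $K$ is not perfect, then $K'$ is a $p'$-group of index $p$ in $K$. The subgroup of $K'$ fixing the fixed points of $c$ is normalised by $c$, so it is trivial or transitive on the support of $c$. Being a $p'$-group, it is trivial. Hence $|K'|\le a^2$ and $|X|\le2p^2(p+2)^2\le p^7$.
\end{proof}

We shall also use, here and in Section \ref{orbits}, Mar\'oti's theorem \cite[Corollary 1.1]{Ma}: a primitive group $T$ of degree $m$ not containing $A_m$ satisfies
\begin{equation}\label{maroti}
|T|<50\,m^{\sqrt m}.
\end{equation}

\begin{proposition}\label{musym}
$\mu(S_n)\ge\lfloor n/p^{32}\rfloor$ for all $n$.
\end{proposition}

\begin{proof}
Write $f(n)=\lfloor n/p^{32}\rfloor$. Let $H\le S_n$ and put $\sigma=\nu|S_n:H|+\alpha(H)$. We show that $\sigma\ge f(n)$ by induction on $n$, and we may suppose that $n\ge p^{32}$.

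\medskip
(a) Suppose that $H\le S_k\times S_{n-k}$ with $0<k<n$. By Lemma \ref{mu}(c) and induction, $\sigma\ge\nu\binom nk+f(k)+f(n-k)$. Legendre's formula gives $\nu\binom nk\ge f(n)-f(k)-f(n-k)$, as required. So we may suppose that $H$ is transitive.

\medskip
(b) Choose an $H$-invariant partition into $m>1$ parts of size $a$, with $a$ as large as possible. Then $H\le S_a\wr S_m$, and Lemma \ref{mu}(c) gives
\[
\sigma\ge\nu|S_n:S_a\wr S_m|+m\,\mu(S_a).
\]
If $p^2\le a<p^{32}$, then $\sigma\ge m\ge f(n)$ by Lemma \ref{mu}(d). Suppose that $p^J\le a<p^{J+1}$ with $J\ge32$. We have
\[
\nu|S_n:S_a\wr S_m|=\sum_{j\ge1}\bigl(\lfloor n/p^j\rfloor-m\lfloor a/p^j\rfloor\bigr)-\nu(m!).
\]
The summands are non-negative, and those with $j>J$ add up to at least $\nu(m!)$. The summand with $j=32$ is $f(n)-mf(a)$. Hence $\sigma\ge f(n)$ by induction.

So we may suppose that $a<p^2$. Then $m>p^{30}$, and it suffices to prove that $\sigma\ge m/p^{15}$. Let $T\le S_m$ be the group induced by $H$ on the set of parts, which is primitive. Let $X\le S_a$ be the group induced on a part $\Delta$ by its stabiliser.

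\medskip
(c) If $T$ does not contain $A_m$, then by (\ref{maroti})
\[
\sigma\ge\nu|S_m:T|\ge m/p-7-\sqrt m\log_2m\ge m/(2p),
\]
since $m>p^{30}$. So suppose that $T\ge A_m$. If $a=1$, then $\sigma\ge\alpha(A_m)$ and we are done by Lemma \ref{mu}(d).

If $1<a<p$, or if $X$ is imprimitive, then $H\le S_{a_1}\wr S_{a_2}\wr S_m$, where $a=a_1a_2$ and one of $a_1,a_2$ lies strictly between $1$ and $p$. For $1<c<p$ and any $m'$ we have
\[
\nu|S_{cm'}:S_c\wr S_{m'}|=\nu((cm')!/m'!)\ge\lfloor m'/p\rfloor.
\]
Taking $(c,m')=(a_1,a_2m)$ or $(a_2,m)$ gives $\sigma\ge\lfloor m/p\rfloor$. So we may suppose that $a\ge p$ and that $X$ is primitive.

\medskip
(d) Let $H_0=H\cap(S_a)^m$. Since $\sigma\ge\nu|(S_a)^m:H_0|$, we may suppose that $\nu|(S_a)^m:H_0|<m/3$. For a set $I$ of parts let $H_0(I)$ be the subgroup of $H_0$ acting trivially on each member of $I$. Number the parts $\Delta_1,\dots,\Delta_m$. The index $|(S_a)^m:H_0|$ is the product over $i$ of the index in $\Sym(\Delta_i)$ of the group induced by $H_0(\{\Delta_1,\dots,\Delta_{i-1}\})$. So this last index is prime to $p$ for some $i$ with $i-1\ge m/2$.

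As $T\ge A_m$, it follows that $H_0(I)$ induces on $\Delta$ a subgroup of $p'$-index in $\Sym(\Delta)$, for every set $I$ of $i-1$ parts other than $\Delta$. This subgroup contains a $p$-cycle. It is subnormal in $X$, and so it contains $O^{p'}(X)$.

Apply Lemma \ref{pcycle} to $X$. In the first case $|H_0|\le p^{7m}$. In the second, choose two such sets $I,I'$ which together contain all parts other than $\Delta$. Then $[H_0(I),H_0(I')]$ is supported on $\Delta$ and contains $[K,K]=K$. So in the second case $H$ has a normal subgroup $K_1\times\dots\times K_m$, where $K_j\le\Sym(\Delta_j)$ is the conjugate of $K$, and this subgroup has index at most $(2p)^m$ in $H_0$.

\medskip
(e) Let $Y/N=H$ and let $\theta\in\Irr(N)$ be $Y$-invariant with $e(Y|\theta)=\alpha(H)$. Passing to an isomorphic character triple, we take $N$ to be central. Let $Y_0$ be the preimage of $H_0$. We claim that some $\varphi\in\Irr(Y_0|\theta)$ has at most $p^{7m}$ conjugates under $Y$. In the first case of (d) this holds because $|\Irr(Y_0|\theta)|\le|H_0|$.

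In the second case let $\tilde K_j$ be the preimage of $K_j$. Since $K_j$ is perfect, the three subgroups lemma shows that an element of $Y$ acting trivially on $\Delta_j$ centralises $\tilde K_j$. Hence the $\tilde K_j$ form a central product over $N$, and the stabiliser of $\Delta_j$ acts on $\Irr(\tilde K_j|\theta)$ through a group of order at most $|X:K|\le2p$. Choose $Y$-conjugate characters $\kappa_j\in\Irr(\tilde K_j|\theta)$. Their product $\kappa$ has at most $(2p)^m$ conjugates, and at most $(2p)^m$ irreducible characters of $Y_0$ lie over each conjugate. Any $\varphi$ over $\kappa$ therefore proves the claim.

Now $Y_\varphi/Y_0$ has index at most $2p^{7m}$ in $S_m$. By Lemma \ref{bochert} it has a subnormal subgroup $A_k$ with $k\ge m/p^{11}$. By (\ref{cliff}) and Lemma \ref{mu},
\[
\sigma\ge e(Y|\theta)\ge e(Y_\varphi|\varphi)\ge\alpha(A_k)\ge m/p^{14}-2\ge m/p^{15}.
\]
\end{proof}

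\noindent{\sc Proof of Theorem \ref{alt}}: By Lemma \ref{mu} and Proposition \ref{musym},
\[
h\ge\mu(G/N)\ge\mu(A_n)\ge\mu(S_n)-1\ge\lfloor n/p^{32}\rfloor-1.
\]
\hfill$\Box$

\section{Classical groups}\label{classical}

Let $\bG$ be a simple, simply connected algebraic group of type $A$, $B$, $C$ or $D$ in characteristic $r$. Let $F$ be a Frobenius endomorphism for an $\bF_q$-structure, and put $G=\bG^F$. Write $\bG^*$ for the dual group and $G^*=\bG^{*F}$. We follow \cite{CE} for Lusztig series and Lusztig induction.

By Jordan decomposition, the degrees in the series $\cE(G,s)$ are the numbers $|G^*:C_{G^*}(s)|_{r'}\,\psi(1)$, where $\psi\in\Irr(C_{G^*}(s))$ lies over a unipotent character of $C^\circ_{\bG^*}(s)^F$. The characters in $\cE(G,s)$ lie over a single character of $Z(G)$, namely the image of $s$ under a natural isomorphism $G^*/O^{r'}(G^*)\to\Irr(Z(G))$.

For $p\ne r$ let $\cE(G,p')$ be the union of the series labelled by $p'$-elements. It meets every block, and its members are trivial on $O_p(Z(G))$. For a semisimple $p'$-element $s$, let $\cE_p(G,s)$ be the union of the series $\cE(G,st)$, where $t$ runs over the $p$-elements of $C_{G^*}(s)$. We use the same notation for other finite reductive groups.

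\begin{proposition}\label{SL}
Let $G=\SL_n^\eta(q)$ with $p\mid q-\eta$, and let $b$ be a block of $G$ with defect group $P$. There is $\xi\in\Irr(b)\cap\cE(G,p')$ with $\dl(P)\le3+\log_p(\hgt(\xi)+1)$.
\end{proposition}

\begin{proof}
Let $\tilde b$ be a block of $\tilde G=\GL_n^\eta(q)$ covering $b$, with a defect group $\tilde P$ such that $P=\tilde P\cap G$. By \cite{FS82} and \cite{Br}, there is a semisimple $p'$-element $s$ such that $\Irr(\tilde b)=\cE_p(\tilde G,s)$ and $\tilde P$ is a Sylow $p$-subgroup of
\[
C_{\tilde G}(s)=\prod_i\GL^{\eta_i}_{m_i}(q^{d_i}),\qquad \eta_iq^{d_i}=(\eta q)^{d_i}.
\]
Let $m$ be the largest $m_i$. Then $\dl(P)\le1+\log_pm$ by Lemma \ref{delta}(b). Lemma \ref{partition} and Jordan decomposition give $\chi\in\cE(\tilde G,s)$ of height at least $\lfloor m/p^2\rfloor$.

A linear character of $\tilde G/G$ fixing $\chi$ corresponds to a central element $z$ such that $zs$ is conjugate to $s$, so it has $p'$-order. Hence the number of constituents of $\chi_G$ is prime to $p$. Let $\xi$ be a constituent lying in $b$. Since $|G:P|$ divides $|\tilde G:\tilde P|$, we have $\hgt(\xi)\ge\hgt(\chi)$. Thus $m<p^2(\hgt(\xi)+1)$.
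\end{proof}

In the next three propositions $\bG$ has rank $n>8$, and $b$ is a block of $G$ with defect group $P\ne1$. If $r=2$ we replace type $B$ by type $C$, which gives the same finite group. The next proof uses a primitive element in the sense of Fong and Srinivasan \cite{FS89}, as in \cite{AE}, and a standard argument of Cabanes and Enguehard for identifying blocks.

\begin{proposition}\label{odd}
Suppose that $p$ is odd and $p\ne r$, and that $p\nmid q-\eta$ if $G=\SL^\eta_{n+1}(q)$. Then $\dl(P)=O(\ell(h(b)))$.
\end{proposition}

\begin{proof}
Let $U$ be the natural module and $I$ its full isometry group, with $I=\GL(U)$ in the linear case. The map $G\to I$ has kernel and cokernel of order prime to $p$, and $p\nmid|Z(G)|$. We identify $p$-subgroups of $G$ with their images. A defect group is a Sylow $p$-subgroup of the centraliser of a $p$-regular element. So $P$ is a Sylow $p$-subgroup of $C_I(x)$ for some $x\in I$.

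Decompose $[U,P]$ into its homogeneous components for $P$. If there is a form, combine each totally isotropic component with its dual. The resulting summands are $x$-stable, and $P$ induces on one of them, say $U_1$, a group $P_1$ with $\dl(P_1)=\dl(P)$. Let $P_1$ act trivially on $C_U(P)$ and on the other summands. Then $P_1\le C_I(x)$ and $P$ normalises $P_1$, so $P_1\le P$.

Take $u\in Z(P_1)$ of order $p$. Then $u\in Z(P)$, and $u$ has no nonzero fixed vector in $U_1$. Its eigenvalues on $U_1$ form a single orbit under the Galois action and the duality given by the form. Hence $C_I(u)$ is the direct product of a classical group and a group $\GL_k^\varepsilon(q^d)$ acting on $U_1$, where $p\mid q^d-\varepsilon$ and $P_1\le\GL_k^\varepsilon(q^d)$. We may suppose that $k>1$, since otherwise $P$ is abelian.

The group $\bM=C_\bG(u)$ is an $F$-stable Levi subgroup. Put $M=\bM^F$. Then $[\bM,\bM]^F=X_1\times X_2$, where $X_1=\SL_k^\varepsilon(q^d)$ contains $P_1'$. As $u\in Z(P)$, there is a block $b_u$ of $M$ with defect group $P$ and $b_u^G=b$. It covers a block $c_1\otimes c_2$ of $X_1\times X_2$ such that $c_1$ has defect group $P\cap X_1$. Choose $\xi_1\in\Irr(c_1)$ as in Proposition \ref{SL}, choose any $\xi_2\in\Irr(c_2)\cap\cE(X_2,p')$, and take $\zeta\in\Irr(b_u)$ over $\xi_1\otimes\xi_2$. The $p$-part of the semisimple label of $\zeta$ is central in $\bM^*$. So after multiplying by a linear character of $p$-power order, we have $\zeta\in\Irr(b_u)\cap\cE(M,p')$. By Lemma \ref{normal}(a),
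\[
\dl(P)\le1+\dl(P\cap X_1)\le4+\log_p(\hgt(\zeta)+1).
\]
It remains to find a character in $b$ of the same height as $\zeta$.

Let $\chi$ be an irreducible constituent of $R_\bM^\bG(\zeta)$. Then $\psi={}^*R_\bM^\bG(\chi)$ is a combination of members of $\cE(M,p')$ in which $\zeta$ occurs. For $p$-regular $y\in M$ we have $\chi(uy)=\psi(uy)=\psi(y)$, the first equality by \cite[Theorem 21.4]{CE}. The restrictions of the members of $\cE(M,p')$ to $p$-regular elements are linearly independent by \cite{Ge}, since $p$ is good and does not divide $|(Z(\bM)/Z^\circ(\bM))^F|$. Thus $\chi$ has a nonzero generalised decomposition number for $(u,b_u)$, and $\chi\in\Irr(b)$ by Brauer's second main theorem.

Up to isogeny, the dual Levi subgroup $\bM^*$ has the same description in the dual classical group, with the same factor $\GL_k^\varepsilon(q^d)$. An element of order $p$ in the centre of this factor gives $t\in Z(\bM^*)^F$ with $C^\circ_{\bG^*}(t)=\bM^*$. Since $p\nmid|Z(G)|$, also $C_{G^*}(t)=\bM^{*F}$. Let $\hat t$ be the corresponding linear character of $M$. By \cite[Theorem 8.27]{CE}, $\pm R_\bM^\bG(\hat t\zeta)$ is an irreducible character of degree $|G:M|_{r'}\zeta(1)$. It agrees with $\pm R_\bM^\bG(\zeta)$ on $p$-regular elements, so it lies in $b$. Its height is $\hgt(\zeta)$.
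\end{proof}

\begin{proposition}\label{even}
Suppose that $p=2\ne r$ and that $\bG$ has type $B$, $C$ or $D$. There is $\chi\in\Irr(b)$, trivial on $Z(G)$, with $\dl(P)=O(\ell(\hgt(\chi)))$.
\end{proposition}

\begin{proof}
By \cite[Proposition 1.5]{En} we have $\Irr(b)=\cE_2(G,s)$ for some $s$ of odd order, and $P$ is isomorphic to a Sylow $2$-subgroup of $\bM^F$, where $\bM$ is dual to the Levi subgroup $\bM^*=C_{\bG^*}(s)$. Let $m$ be the largest rank of a simple component of $\bM^*$, with $m=0$ for a torus. Then $\dl(P)=O(\ell(m))$ by Lemma \ref{delta}(b). If $m\le8$, then any $\chi\in\cE(G,s)$ will do, so let $m>8$.

There is a $2$-element $t\in O^{r'}(\bM^{*F})$ such that $C^\circ_{\bM^*}(t)$ has a component of type $A_{k-1}$ with $k\ge m-2$. If a component of rank $m$ has type $A$, take $t=1$. Otherwise let $k\in\{m-2,m-1\}$ be even. In the symplectic or orthogonal group corresponding to the component of rank $m$, take an isometry which squares to $-1$ on each of $k$ mutually orthogonal isometric planes and is trivial on their orthogonal complement. In the orthogonal case it has trivial spinor norm, as $k$ is even. Lift it to a $2$-element of the simply connected group, and let $t$ be the image in $\bM^{*F}$.

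Since $C_{\bG^*}(st)=C_{\bM^*}(t)$, Lemma \ref{partition} and Jordan decomposition give $\chi\in\cE(G,st)$ with $\nu(\chi(1))\ge\nu|G:\bM^F|+\lfloor k/4\rfloor$. Thus $\hgt(\chi)\ge\lfloor k/4\rfloor$. Finally $Z(G)$ is a $2$-group, so $st\in O^{r'}(G^*)$ and $\chi$ is trivial on $Z(G)$.
\end{proof}

\begin{proposition}\label{defining}
If $p=r$, then $\dl(P)=O(\ell(h(b)))$.
\end{proposition}

\begin{proof}
By \cite[Theorem 6.18]{CE}, $P$ is a Sylow $p$-subgroup, and $\Irr(b)$ consists of all irreducible characters over some $\lambda\in\Irr(Z(G))$ other than the Steinberg character. We find a semisimple $s\ne1$ such that $\cE(G,s)$ lies over $\lambda$ and the root system of $C^\circ_{\bG^*}(s)$ contains a subsystem $A_{n-3}$.

If $\lambda=1$, take a noncentral semisimple element of a long root subgroup $\SL_2(q)$ of $G^*$. If $\lambda\ne1$, let $\bM$ be the standard Levi subgroup obtained by deleting the end nodes of the Dynkin diagram. The fundamental weights at these nodes generate the weight lattice modulo the root lattice, so $[\bM,\bM]\cap Z(\bG)=1$. Hence $\lambda$ extends to a linear character of $\bM^F/[\bM,\bM]^F$, and we take the corresponding $s\in Z(\bM^*)^F$.

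A character in $\cE(G,s)$ corresponding to the Steinberg character of $C^\circ_{\bG^*}(s)^F$ lies in $b$, and has height at least $(n-2)(n-3)/2\ge n$. On the other hand $\dl(P)\le1+\log_2(2n+1)$ by Lemma \ref{delta}(b).
\end{proof}

\begin{corollary}\label{quasisimple}
If $b$ is a block of a quasisimple group $L$, with defect group $P$, then $\dl(P)=O(\ell(h(b)))$.
\end{corollary}

\begin{proof}
We use the classification. We may ignore the finitely many groups $L$ for which $L/Z(L)$ is sporadic, is the Tits group, is alternating of degree less than $8$, or has an exceptional Schur multiplier. If $L/Z(L)$ is of Lie type with algebraic group of rank at most $8$, then it has a faithful representation of bounded degree, so $\delta(L)=O(1)$. The other alternating groups are covered by Lemma \ref{altblocks}.

In the remaining cases $L$ is a central quotient of a group $G$ as above. Inflation takes $b$ into a block of $G$ with a defect group mapping onto $P$. The characters of this block which are trivial on $O_p(Z(G))$ belong to $b$, with the same height. The result now follows from Propositions \ref{SL}--\ref{defining}, noting that $O_p(Z(G))=1$ in Propositions \ref{odd} and \ref{defining}.
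\end{proof}

\section{Permutation groups and linear groups}\label{orbits}

Call an action of a finite group \emph{$h$-bounded} if no orbit has length divisible by $p^{h+1}$. For $h=0$, linear groups with this property are studied in detail in \cite{GLPST}. We need only coarse information, but for all $h$. The first proof finds a subset whose stabiliser has short orbits; for earlier results of this kind see \cite{Ba,Sa}.

\begin{proposition}\label{perm}
Let $d\ge4$ be an integer, and let $T\le\Sym(\Omega)$ have no composition factor $A_m$ with $m>d$. If the action of $T$ on the subsets of $\Omega$ is $h$-bounded, then $\delta(T)=O(\log_pd+\ell(h))$.
\end{proposition}

\begin{proof}
The hypotheses pass to the transitive constituents, so we may suppose that $T$ is transitive. We use two facts.

First, a transitive group $X$ of degree $n$ admits a colouring of the points with at most $48|X|^{1/n}$ colours which is preserved only by the identity \cite[Theorem 1.2]{DHM}. If $X$ has no composition factor $A_m$ with $m>d$, then $|X|\le d^{\,n-1}$ by \cite[Corollary 1.5]{Ma}, so $48d$ colours suffice.

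Second, for primitive groups of degree $m$ not containing $A_m$, the proportion of subsets lying in regular orbits tends to $1$ as $m\to\infty$ \cite{Cam}. So by (\ref{maroti}) there is an absolute constant $m_0$ such that these groups have at least $m$ regular orbits on subsets whenever $m\ge m_0$.

Put $c=\max\{48d,m_0\}$. We find a subset $\Delta$ whose stabiliser $T_\Delta$ lies in a normal subgroup $N$ having all orbits of length less than $c^2$. Then $\delta(N)\le2\log_pc$ and $\nu|T:N|\le h$, and the result follows from Lemma \ref{delta}(a).

If $|\Omega|<c$, take $N=T$. Otherwise choose adjacent terms $\Pi',\Pi$ of a maximal chain of $T$-invariant partitions, whose parts have sizes $a'<c\le a$ respectively. Let $N'\le N''$ be the kernels of $T$ on $\Pi'$ and $\Pi$. The stabiliser of a part of $\Pi$ induces a primitive group $T_1$ on the $m=a/a'$ parts of $\Pi'$ inside it. Colour the parts of $\Pi$ with colours $1,\dots,c$ so that only $N''$ preserves the colouring.

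Suppose that $m<c$ or $T_1\ge A_m$. Let $\Delta$ meet each part of colour $i$ in exactly $i$ points, so that $T_\Delta\le N''$. If $m<c$, then $a<c^2$ and we take $N=N''$. Otherwise $N''$ induces a normal subgroup of $T_1$ having no composition factor $A_m$. This subgroup is trivial, so $N''=N'$, and again we may take $N=N''$.

In the remaining case fix $c$ distinct regular orbits of $T_1$ on subsets. Let $\Delta$ be a union of parts of $\Pi'$ which, inside each part of $\Pi$ of colour $i$, gives a subset in the $i$th orbit. Then $T_\Delta\le N'$, and we take $N=N'$.
\end{proof}

The next proof uses the standard method of counting fixed points.

\begin{proposition}\label{primitive}
Let $W$ be a finite-dimensional $\bF_p$-space, and let $H\le\GL(W)$ be irreducible and primitive. If the action on $W$ is $h$-bounded, then $\delta^*(H)=O(\ell(h))$.
\end{proposition}

\begin{proof}
(a) Let $N\lhd H$. Then $W$ is homogeneous for $N$, so the algebra spanned by $N$ is a matrix algebra $M_k(\bF_q)$, with $q$ a power of $p$. Let $H_N$ be the centraliser in $H$ of its centre, so that $H/H_N$ is cyclic. Write $W=U\otimes_{\bF_q}U'$ with $U=\bF_q^k$. By the Skolem--Noether theorem each element of $H_N$ has the form $g\otimes g'$. This gives a homomorphism $H_N\to\PGL(U)$ with kernel $C_H(N)$. The stabiliser of a nonzero vector $v\otimes v'$ fixes the line through $v$, so the action of $H_N$ on the lines of $U$ is $h$-bounded.

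Let $N_0$ be a normal subgroup of $H$ with $C_H(N)\le N_0\le H_N$. Suppose that:
\begin{enumerate}[(i)]
\item for each $g\otimes g'\in H_N\setminus N_0$ there is $y\in\GL(U)$ with $\dim C_U([g,y])\le k/2$;
\item $k\,|H_N:C_H(N)|<q^{k/4-1}$.
\end{enumerate}
If $U_0$ is an eigenspace of $g$, then $[g,y]=g^{-1}g^y$ fixes $U_0\cap U_0y$ pointwise. So (i) gives $\dim U_0\le3k/4$, and $g$ fixes fewer than $kq^{3k/4}$ lines. There are at least $q^{k-1}$ lines, so by (ii) some line has its stabiliser in $N_0$. Thus $\nu|H_N:N_0|\le h$, and $\delta(H/N_0)=O(\ell(h))$.

\medskip
(b) Let $A$ be a maximal abelian normal subgroup of $H$. It is cyclic, as it acts homogeneously. Put $H_0=C_H(A)$ and let $R=O_r(H_0)$ for a prime $r$. We show that $\delta(H/C_H(R))=O(\ell(h))$. We may suppose that $r\ne p$, as $O_p(H)=1$.

Every characteristic abelian subgroup of $R$ lies in $A$, and so is cyclic and central in $R$. If $R$ had class $c\ge3$, then $\gamma_{c-1}(R)$ would contradict this. So $R$ has class at most two. If $|R'|=r^j$ with $j\ge2$, then the subgroup generated by the $r^{j-1}$th powers would contradict it. So $R/Z(R)$ is elementary abelian, of order $r^{2n}$ say, with a nondegenerate commutator form.

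In (a), with $N=R$, we therefore have $k=r^n$ and $H_N=C_H(Z(R))$. Hence
\[
|H_N:C_H(R)|\le r^{2n}|\GL_{2n}(r)|\le k^{4\log_2k+2}.
\]
Either (ii) holds, or $k$ is bounded by an absolute constant, and then so is $|H_N:C_H(R)|$. It remains to check (i) for $N_0=C_H(R)$. Choose $y\in R$ with $z=[g,y]\ne1$. If $z\in Z(R)$, then $z$ is a nontrivial scalar. Otherwise $z$ is conjugate in $R$ to $\omega z$ for a scalar $\omega\ne1$. In both cases $\dim C_U(z)\le k/2$.

\medskip
(c) Let $N=L_1\cdots L_t$ be the product of an $H$-orbit of components. We show that the group induced by $H$ on this orbit has $\delta=O(\ell(h))$. Here $U=U_1\otimes\dots\otimes U_t$, where $U_i$ is an absolutely irreducible $\bF_qL_i$-module of dimension $m\ge2$, independent of $i$. The image of $H_N$ lies in $\PGL_m(q)\wr S_t$, so has order at most $q^{m^2t}\,t!$. Since $k=m^t$, condition (ii) holds as soon as $t$ exceeds an absolute constant, as we may suppose it does.

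Let $N_0$ be the kernel of $H_N$ on the orbit. If $g$ moves the factor $U_i$ to $U_j$ with $j\ne i$, let $y$ act on $U_i$ as a single unipotent Jordan block, and trivially on the other factors. Then $[g,y]$ acts as a single unipotent Jordan block on each of $U_i$ and $U_j$, and trivially on the other factors. Its fixed space has dimension $k/m$. So (i) holds.

\medskip
(d) Outer automorphism groups of finite simple groups are solvable of bounded derived length (see \cite[Theorem 2.5.12]{GLS} for Lie type). Writing $E=E(H)$, it follows from (c) that $\delta(H/EC_H(E))=O(\ell(h))$. Let $J$ be the intersection of $H_0$, $EC_H(E)$ and all the groups $C_H(R)$ from (b). Then $\delta(H/J)=O(\ell(h))$. Since $E=E(H_0)$, we have $J=E\,C_{H_0}(F^*(H_0))\le F^*(H_0)\le F^*(H)$.
\end{proof}

\begin{corollary}\label{linear}
Let $H$ act faithfully on a finite-dimensional $\bF_p$-space $V$, with $O_p(H)=1$. Suppose that the action is $h$-bounded, and that $H$ has no composition factor $A_m$ with $m>d$, where $d\ge4$. Then $\delta^*(H)=O(\log_pd+\ell(h))$.
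\end{corollary}

\begin{proof}
The action on each composition factor of $V$ is $h$-bounded, and $H$ is faithful on their direct sum. By Lemma \ref{delta}(d) we may suppose that $V$ is irreducible. Write $V=W_1\oplus\dots\oplus W_t$, where $H$ permutes the $W_i$ transitively and the stabiliser of $W_i$ induces a primitive group $H_i$ on it. Let $Y$ be the kernel of the permutation action.

The stabiliser of a nonzero vector of $W_i$ fixes $W_i$, so the action of $H_i$ is $h$-bounded. As $Y$ is a subdirect product of normal subgroups of the $H_i$, Lemma \ref{delta}(d) and Proposition \ref{primitive} give $\delta^*(Y)=O(\ell(h))$. Every subset of $\{1,\dots,t\}$ is the support of a vector, so the action of $H/Y$ on subsets is $h$-bounded. Apply Proposition \ref{perm} and Lemma \ref{delta}(d).
\end{proof}

\section{Reductions}\label{reductions}

We use the following part of the reduction of An and Eaton. Blocks are taken over a complete discrete valuation ring of characteristic zero with algebraically closed residue field of characteristic $p$.

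\begin{proposition}[{\cite[Proposition 6.1]{AE}}]\label{reduce}
Every block of a finite group is Morita equivalent to a block $B$, with isomorphic defect groups, of a finite group $G$ such that:
\begin{enumerate}
\item[(R1)] the blocks of normal subgroups of $G$ covered by $B$ are all $G$-stable;
\item[(R2)] a normal subgroup of $G$ having a nilpotent block covered by $B$ lies in $Z(G)O_p(G)$.
\end{enumerate}
\end{proposition}

We call such a pair $(G,B)$ \emph{reduced}. For a reduced pair the heights control each part of the group.

\begin{proposition}\label{structure}
Let $(G,B)$ be reduced, with defect group $D$, and put $h=h(B)$. Let $L_1,\dots,L_t$ be the components of $G$. Put $E=E(G)$, $K=C_G(E)$ and $G_0=\bigcap_iN_G(L_i)$. Then
\[
{\rm(a)}\ \ \dl(D\cap E),\qquad{\rm(b)}\ \ \delta(G/G_0),\qquad{\rm(c)}\ \ \delta(K)
\]
are all $O(\ell(h))$.
\end{proposition}

\begin{proof}
For $N\lhd G$ write $b_N$ for the block of $N$ covered by $B$, which is unique by (R1). Put $d=p^{32}(h+2)$, and note that $\log_pd=O(\ell(h))$.

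\medskip
(a) Let $b_i$ be the block of $L_i$ covered by $b_E$. As $E$ is a central product, the defect group $D\cap E$ of $b_E$ is a product $P_1\cdots P_t$ of commuting subgroups, where $P_i$ is a defect group of $b_i$. By Lemma \ref{normal}(a) we have $h(b_i)\le h$. Now apply Corollary \ref{quasisimple}.

\medskip
(b) No $P_i$ is central in $L_i$. For otherwise the product of the $G$-conjugates of $L_i$ would have a covered block with central defect group. Such a block is nilpotent, contrary to (R2). Distinct components intersect centrally, so $C_G(D)$ normalises each $L_i$. Thus $C_G(D)\le G_0$, and Lemma \ref{normal}(b) gives
\begin{equation}\label{top}
e(G|\psi)\le h\quad\mbox{for all }\psi\in\Irr(b_{G_0}).
\end{equation}
By Theorem \ref{alt}, the group $T=G/G_0\le S_t$ has no composition factor $A_m$ with $m>d$.

Let $\bar b_i$ be the block of $L_i/O_p(Z(L_i))$ corresponding to $b_i$. It has positive defect. By Lemma \ref{two} we can colour the disjoint union of the sets $\Irr(\bar b_i)$ red and blue, $G$-invariantly, so that both colours occur for each $i$.

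Given $\Delta\subseteq\{1,\dots,t\}$, choose $\theta_i\in\Irr(\bar b_i)$ to be red exactly when $i\in\Delta$. The $\theta_i$ are trivial on $O_p(Z(L_i))$, and on $O_{p'}(Z(L_i))$ they lie over the characters determined by $b_E$. So their product defines a character $\theta\in\Irr(b_E)$. Take $\psi\in\Irr(b_{G_0})$ over $\theta$. The constituents of $\psi_E$ are $G_0$-conjugate to $\theta$, so they all have $\Delta$ as their set of red positions. Hence $G_\psi/G_0\le T_\Delta$, and $\nu|T:T_\Delta|\le h$ by (\ref{cliff}) and (\ref{top}). Now apply Proposition \ref{perm}.

\medskip
(c) Put $Q=O_p(G)$ and $Z=O_{p'}(G)$. By (R2), $Z$ is central. Let $\lambda\in\Irr(Z)$ be the character in $b_Z$. We have $F(G)=Q\times Z\le K$, and $C_K(Q)=C_G(F^*(G))\le QZ$. Defect groups of $b_K$ contain $Q$. So Lemma \ref{normal}, applied to $QZ\lhd K$ and to $K\lhd G$, gives
\begin{equation}\label{bottom}
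e(K|v\times\lambda)\le h\quad\mbox{for all }v\in\Irr(Q).
\end{equation}
Also $h(b_Q)\le h$, so $\dl(Q)=O(\ell(h))$ by Lemma \ref{delta}(c). It remains to bound $\delta(H)$, where $H=K/QZ$.

Since $Z$ is a central $p'$-group and $Q=O_p(K)$, we have $O_p(H)=1$. Let $V=\Irr(Q/\Phi(Q))$. As $C_K(Q)\le QZ$, the kernel of $H$ on $V$ is a $p$-group, and so is trivial. By (\ref{cliff}) and (\ref{bottom}) the action on $V$ is $h$-bounded. By (\ref{bottom}) and Theorem \ref{alt}, $H$ has no composition factor $A_m$ with $m>d$. Hence $\delta^*(H)=O(\ell(h))$ by Corollary \ref{linear}.

Finally $F(H)$ is a $p'$-group, so to bound $\delta(F^*(H))$ it suffices to consider one component of $H$. This is the image of a component $L$ of $K/Q$. Identify $Z$ with its image in $K/Q$. By Lemma \ref{maxdef}, $L$ has a block $c$ of maximal defect over $\lambda_{Z\cap L}$. Each $\xi\in\Irr(c)$ extends to a character of $LZ$ over $\lambda$, and so lies under some $\chi\in\Irr(K/Q\,|\,\lambda)$. As $L$ is subnormal, $\xi(1)$ divides $\chi(1)$. So $h(c)\le h$ by (\ref{bottom}) with $v=1$, and $\delta(L)=O(\ell(h))$ by Corollary \ref{quasisimple}.
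\end{proof}

\noindent{\sc Proof of Theorem \ref{main}}: A Morita equivalence over the valuation ring induces a height-preserving bijection of irreducible characters. So by Proposition \ref{reduce} we may suppose that $(G,B)$ is reduced. In the notation of Proposition \ref{structure}, intersect $D$ with the normal series $E\le EK\le G_0\le G$. This gives
\[
\dl(D)\le\dl(D\cap E)+\delta(K)+\delta(G_0/EK)+\delta(G/G_0).
\]
The group $G_0/EK$ embeds in $\prod_i\Out(L_i)$, which is solvable of bounded derived length. The other three terms are $O(\ell(h(B)))$ by Proposition \ref{structure}.\hfill$\Box$

\bigskip
\noindent{\sc Proof of Corollary \ref{sylow}}: In a block of maximal defect, the height of $\chi$ is $\nu(\chi(1))$. Apply Theorem \ref{main} to the principal block, or to the block given by Lemma \ref{maxdef}.\hfill$\Box$

\end{document}
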